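\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pr}{\partial}
\newcommand{\qb}{\bar q}
\newcommand{\les}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sD}{\mathsf D}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\Ffr}{\mathfrak F}
\newcommand{\Bfr}{\mathfrak B}
\newcommand{\Xfr}{\mathfrak X}
\newcommand{\hot}{\widehat\otimes}
\newcommand{\Hb}{\underline H}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
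\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\err}{\mathrm{err}}

\title{\textbf{Electromagnetic-gravitational perturbations of Kerr--Newman spacetime: mode stability and decay\\ in the full subextremal range}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove boundedness, integrated local energy decay and pointwise decay for the positive spin Teukolsky system of coupled electromagnetic-gravitational perturbations of Kerr--Newman. The result holds for all subextremal parameters with $Q\ne0$ and requires no symmetry. For rotating charged black holes such estimates were known when $|a|,|Q|\ll M$, and when $|a|\ll M$ in axial symmetry. We also exclude exponentially growing modes, for both signs of the spin. This extends to the closed upper half-plane the mode stability recently proved by Hintz on the real axis.
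\end{abstract}

\tableofcontents

\section{Introduction}

A black hole with mass $M$, angular momentum $Ma$ and charge $Q$ is described by the \textbf{Kerr--Newman} solution of the Einstein--Maxwell equations,
\[
g=-\frac{\Delta}{|q|^2}(dt-a\sin^2\theta\,d\phi)^2+\frac{|q|^2}{\Delta}dr^2+|q|^2d\theta^2+\frac{\sin^2\theta}{|q|^2}\big(a\,dt-(r^2+a^2)d\phi\big)^2,
\]
where $q=r+ia\cos\theta$ and $\Delta=r^2-2Mr+a^2+Q^2$. It is subextremal if $a^2+Q^2<M^2$. Two questions can be asked about its radiative linear perturbations.
\begin{enumerate}
\item[(a)] \emph{Mode stability}: are there outgoing solutions with time dependence $e^{-i\omega t}$ and $\Im\omega\ge0$?
\item[(b)] \emph{Boundedness and decay}: do general solutions remain bounded, and do they disperse?
\end{enumerate}
For Kerr, (a) goes back to Whiting \cite{Wh}; see \cite{SR} for real frequencies. Question (b) was answered for all $|a|<M$ in \cite{DRSR} for scalar waves and in \cite{SRT,Mi} for the Teukolsky equation.

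\subsection{Previous results in Kerr--Newman}

When $a$ and $Q$ are both non-zero, the spin-1 and spin-2 fields are coupled, and the classical separation of variables fails \cite[\S111]{Ch}. Giorgi \cite{G1} introduced gauge-invariant quantities $A,\Ffr,\Bfr,\Xfr$ that satisfy four first order relations and, as a consequence, a \textbf{Teukolsky system}. The main theorem of \cite{G1} transforms this system into generalized Regge--Wheeler equations for two tensors $\mathfrak p,\mathfrak q^{\mathbf F}$. That paper also sketches an energy estimate for $|a|\ll M$, conditional on a Morawetz estimate.

Boundedness and decay were later proved by Giorgi \cite{G2} for $|a|,|Q|\ll M$, and by Giorgi--Wan \cite{GW} for $|a|\ll M$, $|Q|<M$ in axial symmetry. Linear stability is known for $a=0$ \cite{G0}, and for $|a|,|Q|\ll M$ by work of He \cite{He}. A positive energy for axisymmetric perturbations was constructed in \cite{MG}, and numerical evidence for (a) was given in \cite{DGS}.

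The work closest to ours is that of Hintz \cite{Hi}. He found a matrix integrating factor that separates the first order system, and he proved mode stability for \emph{real} $\omega$ in the whole subextremal range. We use both results. Hintz points to deformation arguments as a way of reaching $\Im\omega>0$, but his theorem does not cover that case, nor question (b).

\subsection{From real modes to decay}

Here is a rough version of our result. The precise statements are Theorems \ref{thm:mode} and \ref{thm:main}.

\begin{theorem}
Let $a^2+Q^2<M^2$ and $Q\neq0$. The Teukolsky system has no outgoing modes with $\Im\omega\ge0$. For every linear perturbation with regular data, the quantities $A,\Ffr,\Bfr,\Xfr$ have bounded energy and satisfy an integrated decay estimate, with the loss of one derivative. On regions of bounded $r$, these quantities and $\mathfrak p,\mathfrak q^{\mathbf F}$ decay like $\tau^{-5/2+\delta}$.
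\end{theorem}

Three difficulties have to be overcome.

\emph{Growing modes.} For non-real $\omega$ the angular eigenvalue $\lambda$ is not real, and it enters Hintz's transformed radial equation both linearly and quadratically. We find an inequality for $\lambda$ that makes Whiting's positivity argument work.

\emph{High frequencies.} The radial system has complex coefficients, and both trapping and superradiance occur. We construct a current, cubic in the frequencies, that is almost conserved across turning points and across the trapped set.

\emph{Return to physical space.} The angular operator has an orthonormal eigenbasis only for real $\omega$, so our sharp estimate is confined to the real axis. A crude determinant bound and the Phragm\'en--Lindel\"of principle then justify the inversion of the Fourier transform. Determinant bounds are combined with a maximum principle in a similar way in \cite{TZ}.

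\medskip
Section \ref{sec:system} introduces the equations and Section \ref{sec:statement} states the theorems. Section \ref{sec:sep} recalls the separation of variables, and Section \ref{sec:mode} proves mode stability. The horizon and null infinity are treated in Section \ref{sec:ends}, and real frequencies in Section \ref{sec:real}. Section \ref{sec:proof} completes the proof. The algebra is collected in Appendix \ref{app}.

\section{The Teukolsky system in first order form}\label{sec:system}

We fix subextremal parameters with $Q>0$; the system below depends only on $Q^2$. Implicit constants may depend on $M,a,Q$ and on the indices of the norms.

\subsection{Coordinates and angular operators}

We use ingoing coordinates $(v,r,\theta,\varphi)$, with $dv=dt+(r^2+a^2)\Delta^{-1}dr$ and $d\varphi=d\phi+a\Delta^{-1}dr$. We work in $\{r\ge r_+\}$, where $r_+$ is the larger root of $\Delta$. Smoothness is understood up to $r=r_+$, and $\pr_r$ is taken at fixed $v$. Two time functions will be used:
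\[
t_*=v-r,\qquad \tau=v-\zeta(r).
\]
Here $\zeta'=1$ near $r_+$, $\zeta'=2(r^2+a^2)/\Delta-M^2/r^2$ for large $r$, and $\zeta'\,(2(r^2+a^2)-\zeta'\Delta)>a^2$ everywhere. The level sets of both functions are spacelike and cross the future horizon. Those of $\tau$ end at future null infinity.

Set $\alpha=ia\sin\theta$, $\cK=(r^2+a^2)\pr_v+a\pr_\varphi$ and $\fD=\Delta\pr_r+2\cK-\Delta'$. The operators
\[
\eth=\pr_\theta+\tfrac i{\sin\theta}\pr_\varphi-\cot\theta,\qquad \bar\eth=\pr_\theta-\tfrac i{\sin\theta}\pr_\varphi+2\cot\theta
\]
map spin weight $1$ to $2$, and $2$ to $1$. A \emph{pair} is a column whose entries have spin weights $2$ and $1$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb S^2)$. On pairs we define
\[
\sD=\mat0\eth{-\bar\eth}0,\qquad \Gamma=\mat0\alpha\alpha0,\qquad J=\mat100{-1},\qquad \cA_0=\sD+\Gamma\pr_v .
\]
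The matrix $\Gamma$ is smooth and skew-adjoint. The operator $\sD$ is elliptic and self-adjoint, and it commutes with the generators of rotations $\Omega_1,\Omega_2,\Omega_3=\pr_\varphi$. On harmonics of degree $\ell\ge1$ one has $\sD^2=(\ell-1)(\ell+2)$. Hence $\|\pr_\varphi f\|\le\|\sD f\|+\|f\|$, and therefore
\begin{equation}\label{eq:ang}
r^2\|\pr_vf\|\le\|\cK f\|+|a|\,\|\cA_0f\|+|a|\,\|f\|,\qquad \|\Omega_if\|\les\|\cA_0f\|+\|\pr_vf\|+\|f\|.
\end{equation}

\subsection{The equations}

Let $A,\Ffr,\Bfr,\Xfr$ be the gauge-invariant tensors of \cite[\S5]{G1}, expressed in the principal frame of \cite[\S4.1]{G1}. Define
\[
\mathfrak a=\Delta^2\frac{\qb}{q}A_{11},\qquad \mathfrak x=\frac{\Delta^2\qb^{1/2}}{2Qq^{1/2}}\Xfr_1,\qquad \mathfrak f=-\frac{\Delta\qb}{Q}\Ffr_{11},\qquad \mathfrak b=-\frac{\Delta\qb^{7/2}}{2Qq^{1/2}}\Bfr_1 .
\]
The powers of $\Delta$ make these scalars regular at the future horizon. We form the pairs $\Psi_-=(\mathfrak a,\mathfrak x)$ and $\Psi_+=(\mathfrak f,\mathfrak b)$. We shall also group the unknowns as $\bU=(\mathfrak a,\mathfrak b)$ and $\bV=(\mathfrak x,\mathfrak f)$. Put $\mu=M-Q^2/q$ and $\mu_\pm=3\mu\pm Q^2\qb/q^2$.

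The relations of \cite[Proposition 5.7]{G1} hold for every linear perturbation. By Appendix \ref{app:system} they are equivalent to $P\Psi=0$, where
\begin{equation}\label{eq:P}
\begin{split}
(P\Psi)_-&=-\pr_r\Psi_-+\cA_0\Psi_++\tfrac3{\qb}(\Psi_-+\Gamma\Psi_+)+\diag(2\mu_-,-2q/\qb^2)\Psi_+,\\
(P\Psi)_+&=\fD\Psi_+-\cA_0\Psi_-+\tfrac3{\qb}(\Delta\Psi_+-\Gamma\Psi_-)-\diag(q/\qb^2,-2\mu_+)\Psi_- .
\end{split}
\end{equation}
This is also the system of \cite[Ch.~11, (139)--(142)]{Ch}, called the positive spin system in \cite{Hi}. The \emph{negative spin system} is obtained, in outgoing coordinates $(u,r,\theta,\varphi)$, by replacing $(\pr_v,\pr_\varphi)$ with $(-\pr_u,-\pr_\varphi)$ in \eqref{eq:P}.

\subsection{The norms}

Let $Z$ range over words in $\pr_v,\pr_r,\Omega_i$, and let $|Z|$ be the length of $Z$. For solutions and for sources we use, respectively, the following functions of $(v,r)$:
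\[
|\Psi|_n^2=\sum_{|Z|\le n}\big(r^{-6}\|Z\Psi_-\|^2+r^{-4}\|Z\Psi_+\|^2\big),\qquad
|F|_{*,n}^2=\sum_{|Z|\le n}\big(r^{-6}\|ZF_-\|^2+r^{-8}\|ZF_+\|^2\big).
\]
The energy and the bulk on a level set of $\tau$ are
\[
E^n_p(\tau)=\sum_{|Z|\le n}\int_{r_+}^\infty r^{p-6}\big(\|Z\Psi_-\|^2+\|Z\Psi_+\|^2\big)dr,\qquad B^n_p(\tau)=\int_{r_+}^\infty r^{p-1}|\Psi|_n^2\,dr .
\]
Neither degenerates at the horizon or at trapping, and $E^n_{p-1}\les B^n_p$.

\section{Statement of the main theorems and remarks}\label{sec:statement}

For $\omega\in\mathbb C$ and $m\in\mathbb Z$ we write
\[
\sigma=-\omega,\qquad K=(r^2+a^2)\sigma+am,\qquad \Theta=\exp\Big(i\int^r K\Delta^{-1}dr\Big).
\]
Following \cite{Hi}, a solution $e^{i\sigma v+im\varphi}\Psi(r,\theta)$ of $P\Psi=0$ with $\omega\ne0$ is \emph{outgoing} if it is smooth up to $r_+$ and $\Theta^2\Psi=O(r^C)$ for some $C$. For $\omega=0$ one requires instead $\Psi_-=O(r)$ and $\Psi_+=O(1)$. These bounds are imposed on all derivatives in $r\pr_r$ and in the angles. A mode of the negative spin system with $\Im\omega>0$ is outgoing if its profile in outgoing coordinates is $O(r^C)$ and $\Theta^{-2}\Delta^{-2}\Psi_-$, $\Theta^{-2}\Delta^{-1}\Psi_+$ are smooth up to $r_+$.

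\begin{theorem}[Hintz \cite{Hi}]\label{thm:hintz}
For subextremal parameters with $Q\ne0$, every outgoing mode with $\omega\in\mathbb R$, of either spin system, vanishes.
\end{theorem}

Our two main results hold for all parameters with $a^2+Q^2<M^2$ and $Q\neq0$.

\begin{theorem}\label{thm:mode}
Every outgoing mode with $\Im\omega>0$, of either spin system, vanishes.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\Psi$ be a smooth solution of $P\Psi=0$ in $\{\tau\ge0\}$. For $n\ge2$, $1<p\le p'<6$ and $0\le\tau_1\le\tau_2$,
\begin{align}
E^n_p(\tau_2)+\int_{\tau_1}^{\tau_2}B^n_p\,d\tau&\les E^{n+1}_p(\tau_1),\label{eq:main}\\
E^n_p(\tau_1)+\int_{\tau_1}^{\infty}B^n_p\,d\tau&\les(1+\tau_1)^{p-p'}E^{n+10}_{p'}(0).\label{eq:decay}
\end{align}
For every word $Z$ and $0<\delta<1$ we have the pointwise bound
\begin{equation}\label{eq:point}
r^{-3}|Z\Psi_-|+r^{-2}|Z\Psi_+|\les(r+\tau)^{-5/2+\delta}\,E^{|Z|+13}_{6-\delta}(0)^{1/2}.
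\end{equation}
\end{theorem}

We make some remarks on these statements.
\begin{enumerate}
\item For large $r$, \eqref{eq:point} gives $|A|+|\Ffr|+|\Xfr|+r^2|\Bfr|\les r^{-1}(r+\tau)^{-5/2+\delta}$.
\item The tensors of \cite[Theorem 7.3]{G1} are rescalings of $(\nabla_3+C_1)\Bfr$ and $(\nabla_3+C_2)\Ffr$. By Appendix \ref{app:system}, $|\mathfrak p|+|\mathfrak q^{\mathbf F}|\les|\pr_r\Psi_+|+r^{-1}|\Psi_+|$. So the solutions of the generalized Regge--Wheeler system that arise from perturbations are $O(r^2(r+\tau)^{-5/2+\delta})$, with no smallness of $a$ or $Q$.
\item The theorems stop short of full linear stability. Like the estimates of \cite{G2}, Theorem \ref{thm:main} concerns the positive spin quantities. We do not prove decay for the negative spin system, and we do not estimate gauge-dependent quantities. Trapping makes some loss of derivatives natural in the integrated estimate, but we do not remove the loss from the energy bound either. The constants are obtained by compactness and are not explicit.
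\end{enumerate}

\section{The separation of variables}\label{sec:sep}

We define the constants
\[
\gamma=\frac{2Q^2}{M^2-Q^2},\qquad \nu=\frac{\gamma M}{Q},\qquad h_0=\frac{3M}{2Q},\qquad r_0=\frac{Q^2}M,
\]
which satisfy $\nu^2=\gamma(\gamma+2)$ and $r_0<r_+$. With $N=\left(\begin{smallmatrix}-\alpha&\Delta\\1&\alpha\end{smallmatrix}\right)$, set
\begin{equation}\label{eq:T}
\tilde\bU=\frac{\bar\mu}2\bU+\frac{Q^2}qN\bV,\qquad \tilde\bV=Q\Big(\frac1{2\qb}N\bU+\mu\bV\Big),\qquad Y_-=(\tilde\bU_1,\tilde\bV_1),\quad Y_+=(\tilde\bV_2,\tilde\bU_2).
\end{equation}
The next proposition is Hintz's separation \cite{Hi}, in variables that are regular at the horizon and with a source term. A proof is given in Appendix \ref{app:sep}.

\begin{proposition}\label{prop:sep}
The map $\Psi\mapsto Y$ is pointwise invertible, with $|Y|_n\simeq|\Psi|_n$. There is a pointwise invertible map $F\mapsto G$, with $|G|_{*,n}\simeq|F|_{*,n}$, such that $P\Psi=F$ is equivalent to
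\begin{equation}\label{eq:sep}
(\pr_r-\gamma\pr_v)Y_-=(\cA+h)Y_++G_-,\qquad(\fD+\gamma\Delta\pr_v)Y_+=(\cA-h)Y_-+G_+,
\end{equation}
where $h=h_0-\nu(r-r_0)\pr_v$ and $\cA=\sD+h_0J+\big((1+\gamma)\Gamma+i\nu a\cos\theta\,J\big)\pr_v$.
\end{proposition}

For time dependence $e^{i\sigma v}$ we have $\cA=\cA(\sigma)=\cA(0)+\sigma\dot\cA$. Both coefficients are self-adjoint, and since $J$ anticommutes with $\sD$ and $\Gamma$,
\begin{equation}\label{eq:Acoef}
\cA(0)^2=\sD^2+h_0^2,\qquad \dot\cA^2=a^2\big(\sin^2\theta+\gamma(\gamma+2)\big)\le a^2(1+\gamma)^2 .
\end{equation}
Let $S$ have azimuthal number $m$, with $\cA(\sigma)S=\lambda S$ and $\|S\|=1$. For solutions $e^{i\sigma v}Y_\pm(r)S$, system \eqref{eq:sep} becomes the \textbf{radial system}
\begin{equation}\label{eq:rad}
\begin{split}
\pr_rY_--i\gamma\sigma Y_-&=(\lambda+h)Y_++G_-,\\
\Delta\pr_rY_++(2iK+i\gamma\sigma\Delta-\Delta')Y_+&=(\lambda-h)Y_-+G_+,
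\end{split}
\end{equation}
where now $h=h_0-ih_1$ and $h_1=\nu\sigma(r-r_0)$. Let $\pr_\xi=\sqrt\Delta\,\pr_r$ and $X=\Theta(\Delta^{-1/4}Y_+,\Delta^{-3/4}Y_-)$. For $G=0$ we get
\begin{equation}\label{eq:X}
\pr_\xi X=\mathbb AX,\qquad \mathbb A=\mat{-ik-c_0}{\lambda-h}{\lambda+h}{ik+c_0},\qquad k=\frac{K+\gamma\sigma\Delta}{\sqrt\Delta},\quad c_0=-\frac{3\Delta'}{4\sqrt\Delta}.
\end{equation}
Put $\Lambda=\lambda^2-2\gamma am\sigma-\gamma(\gamma+2)a^2\sigma^2$. We show in Appendix \ref{app:det} that
\begin{equation}\label{eq:det}
\lambda^2+h_1^2-k^2=\Lambda-\frac{K^2}\Delta,\qquad -\det\mathbb A=\Lambda-\frac{K^2}{\Delta}+3i\,\pr_\xi\Big(\frac K{\sqrt\Delta}\Big)+c_0^2-h_0^2,
\end{equation}
and that, for real $\sigma$,
\begin{equation}\label{eq:Lambda}
\Lambda=\|(\sD+i\sigma\Gamma)S\|^2+O(1+|\sigma|).
\end{equation}

For complex $\sigma$, the adjoint $\cA(\sigma)^*$ is a bounded perturbation of $\sD$, whose resolvent lies in a Schatten class. By Keldysh's theorem \cite[Ch.~V]{GK}, its root vectors are complete. Hence a non-zero mode solution of the homogeneous system \eqref{eq:sep} has a non-zero Riesz projection for some eigenvalue $\lambda$ of $\cA(\sigma)$. Applying a suitable power of $\cA-\lambda$, we obtain a non-zero solution of \eqref{eq:rad} with $G=0$. It inherits the regularity and growth in $r$ of the original mode. We call this step \emph{separating the mode}.

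\section{Mode stability}\label{sec:mode}

\subsection{An inequality for the angular eigenvalues}

\begin{lemma}\label{lem:angular}
Let $\Im\sigma\ne0$, let $\lambda$ be an eigenvalue of $\cA(\sigma)$, and let $0\le t\le2h_0$. Then
\[
\frac{\Im\big(\bar\sigma(\lambda-h_0)(\lambda+h_0-t)\big)}{\Im\bar\sigma}\ge-a^2(1+\gamma)^2|\sigma|^2 .
\]
\end{lemma}

\begin{proof}
Expand $(\cA-h_0)(\cA+h_0-t)=H_0+\sigma H_1+\sigma^2\dot\cA^2$. The coefficients are symmetric operators. Pairing with a normalized eigenfunction $S$, we see that the left-hand side of the inequality equals $\langle H_0S,S\rangle-|\sigma|^2\langle\dot\cA^2S,S\rangle$. The roots of $(x-h_0)(x+h_0-t)$ lie in $[-h_0,h_0]$, while the spectrum of $\cA(0)$ lies in $\{|x|\ge h_0\}$ by \eqref{eq:Acoef}. Thus $H_0\ge0$, and the bound for $\dot\cA^2$ in \eqref{eq:Acoef} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mode}}

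Steps 1 and 2 adapt to complex frequencies the transform of \cite{Hi}, which is inspired by \cite{PV}. Step 3 follows the scheme of \cite{Wh,SR}, with Lemma \ref{lem:angular} as the new input.

Consider first the positive spin system. After separating the mode, we have a non-zero solution of \eqref{eq:rad} with $G=0$ and $\epsilon=-\Im\sigma>0$. It is smooth at $r_+$, and $\Theta^2Y$ grows at most polynomially.

\medskip\noindent\emph{Step 1: a solution of the transposed system.} The functions $W_-=\Delta^{-1}\Theta^2Y_+$ and $W_+=-\Delta^{-2}\Theta^2Y_-$ satisfy, for $r>r_+$,
\begin{equation}\label{eq:transp}
\begin{split}
(\pr_r+i\gamma\sigma)W_-+(\lambda-h)W_+&=0,\\
-\pr_r(\Delta W_+)+(2iK+i\gamma\sigma\Delta-\Delta')W_+-(\lambda+h)W_-&=0 .
\end{split}
\end{equation}
We claim that \eqref{eq:transp} has a non-zero distributional solution on $\mathbb R$ that is supported in $[r_+,\infty)$ and grows polynomially. Let $x=r-r_+$ and $s=2iK(r_+)/\Delta'(r_+)$. Then $\Re s>0$, and $W_-$, $W_+$ are smooth multiples of $x^{s-1}$, $x^{s-2}$.

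If $s\ne1$, replace these powers by the homogeneous distributions $x_+^{s-1}$, $x_+^{s-2}$. Each left-hand side in \eqref{eq:transp} is then $x_+^{s-2}$ times a smooth function that vanishes for $x>0$. Hence it is zero.

If $s=1$ and $\lambda=h(r_+)$, then $(W_-,W_+)=(0,\delta(x))$ is a solution. If $s=1$ and $\lambda\ne h(r_+)$, the second equation of \eqref{eq:rad} forces $Y_-(r_+)=0$, so $W$ is smooth up to $r_+$. We extend it by zero and add $c\,\delta(x)$ to $W_+$, where $W_-(r_+)+(\lambda-h(r_+))c=0$. This proves the claim.

\medskip\noindent\emph{Step 2: the Laplace transform.} For $z>0$ let $\widehat W(z)=\int e^{-i\sigma zr}W\,dr$. This function is analytic, and it is $O(z^Ce^{-\epsilon r_+z})$ together with its derivatives as $z\to\infty$. Under the transform, $\pr_r$ becomes $i\sigma z$ and $r$ becomes $i\sigma^{-1}\pr_z$. Eliminating $\widehat W_-$ gives
\begin{equation}\label{eq:O}
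\mathcal O\widehat W_+=0,\qquad \mathcal O=\sigma^2(z-\gamma)\Delta-2\sigma K-i\sigma\Delta'+(\lambda+h)\frac1{z+\gamma}(\lambda-h),
\end{equation}
where $\Delta,K,\Delta',h$ are evaluated at $r=i\sigma^{-1}\pr_z$. For $z>2$ set $\varrho=z^{-3}(z+\gamma)^{-1}$ and $\Xi=e^{iM\sigma z}(z-2)^{2iM\sigma}$. By Appendix \ref{app:whiting}, $\mathcal O=z^3\,\Xi^{-1}\mathcal S\,\Xi$, where
\begin{equation}\label{eq:S}
\begin{split}
\mathcal S&=-\pr_z\,z(z-2)\varrho\,\pr_z+\varrho\Big[(\lambda-h_0)\Big(\lambda+h_0-\frac\nu{z+\gamma}\Big)-2am(z+\gamma)\sigma-\sigma^2\mathcal W\Big],\\
\mathcal W&=\frac{M^2z^3}{z-2}-(a^2+Q^2)z^2+2a^2z+a^2\gamma(\gamma+2).
\end{split}
\end{equation}
Thus $w=\Xi\,\widehat W_+$ solves $\mathcal Sw=0$. As $z\to\infty$ it decays like $z^Ce^{-\epsilon(r_+-M)z}$. Near $z=2$ we have $|w|+(z-2)|w'|\les(z-2)^{2M\epsilon}$.

\medskip\noindent\emph{Step 3: positivity.} Multiply $\mathcal Sw=0$ by $\bar\sigma\bar w$ and integrate over $(2,\infty)$. There are no boundary terms. We take the imaginary part, which removes the term containing $m$, and divide by $\Im\bar\sigma$. Since $0<\nu/(z+\gamma)\le Q/M\le2h_0$, Lemma \ref{lem:angular} gives
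\[
\int_2^\infty\varrho\Big(z(z-2)|w'|^2+|\sigma|^2\big(\mathcal W-a^2(1+\gamma)^2\big)|w|^2\Big)dz\le0 .
\]
On the other hand,
\[
\mathcal W-a^2(1+\gamma)^2\ge(M^2-a^2-Q^2)z^2+a^2(2z-1)>0 .
\]
So $\widehat W_+=0$, and then $\widehat W_-=0$ by \eqref{eq:transp}. This contradicts Step 1.

\medskip\noindent\emph{The negative spin system.} Reversing the signs of $\sigma$ and $m$ and separating the mode, we obtain a solution of \eqref{eq:rad} with $\Im\sigma>0$ and polynomial growth. It satisfies $Y_-\in x^{2-s}C^\infty$ and $Y_+\in x^{1-s}C^\infty$, where now $\Re s<0$. Its extension by zero therefore solves \eqref{eq:rad} on $\mathbb R$. The transform $\widehat Y_+=\int e^{i\sigma zr}Y_+dr$ is annihilated by the formal transpose of $\mathcal O$. Hence $w=\Xi^{-1}z^3\widehat Y_+$ solves $\mathcal Sw=0$, with the same bounds as above and $\epsilon=\Im\sigma$. Step 3 applies unchanged. \qed

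\subsection{Solutions of finite norm}

\begin{lemma}\label{lem:unique}
Let $\Im\omega\ge0$ and $p>0$. Suppose that $e^{-i\omega t_*}\psi$ has azimuthal number $m$ and is annihilated by $P$. If $\psi$ is locally $H^2$ up to $r_+$ and $\int r^{p-1}|\psi|_0^2\,dr<\infty$, then $\psi=0$.
\end{lemma}

\begin{proof}
Separate the mode. By Theorems \ref{thm:hintz} and \ref{thm:mode}, it suffices to show that the result is outgoing.

At $r_+$ the system \eqref{eq:rad} is Fuchsian, with exponents $0$ and $1-s$, where $\Re s\ge0$. A solution that is not smooth contains a term $x^{1-s}$ with $1-s\notin\{0,1\}$, or a term $\log x$ or $x\log x$. None of these lies in $H^2$.

Let $\sigma\ne0$. By \eqref{eq:det}, the eigenvalues of $\Delta^{-1/2}\mathbb A$ at infinity are $\pm(iK/\Delta+\frac3{2r})+O(r^{-2})$. So there are two solutions $X\sim\Theta^{\pm1}r^{\pm3/2}$, with differentiable asymptotic expansions \cite[Ch.~5]{CL}. The first has $|\psi|_0\simeq e^{r\Im\omega}$ and is excluded. The second is outgoing.

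Let $\sigma=0$. Then infinity is a regular singular point for $(Y_-,rY_+)$. The exponents solve $e(e-3)=\lambda^2-h_0^2=(\ell-1)(\ell+2)$, so they are $\ell+2$ and $1-\ell$. The first is excluded, and the second gives $Y_-=O(1)$ and $Y_+=O(r^{-1})$.
\end{proof}

\section{Estimates near the horizon and near null infinity}\label{sec:ends}

\subsection{The energy current}

Let $B$ be the matrix formed by the last two terms in each line of \eqref{eq:P}. Define
\[
j^v[\Psi]=2(r^2+a^2)\|\Psi_+\|^2+2\Re\langle\Gamma\Psi_+,\Psi_-\rangle,\qquad j^r[\Psi]=\Delta\|\Psi_+\|^2-\|\Psi_-\|^2 .
\]
For any weight $y(r)$,
\begin{equation}\label{eq:id}
2y\Re\langle P\Psi,\Psi\rangle=\pr_v(yj^v)+\pr_r(yj^r)+y'\|\Psi_-\|^2-(y'\Delta+3y\Delta')\|\Psi_+\|^2+2y\Re\langle B\Psi,\Psi\rangle .
\end{equation}
Since $P-B$ does not couple $\bU$ with $\bV$, these two may be given different weights. The fluxes through the level sets of $t_*$ and $\tau$ are
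\[
j^v-j^r\simeq\|\Psi_-\|^2+r^2\|\Psi_+\|^2,\qquad j^v-\zeta'j^r\simeq\|\Psi_-\|^2+\|\Psi_+\|^2,
\]
and $j^r\le0$ at $r_+$. So $P$ is symmetric hyperbolic, and no boundary condition is needed at the horizon.

The next estimate combines the red-shift and $r^p$ methods of Dafermos--Rodnianski \cite{DR1,DR2}.

\begin{proposition}\label{prop:ends}
Let $n\ge2$ and $0<p<6$. There are an interval $I=[r_1,r_2]\subset(r_+,\infty)$, positive constants $c,C,C_0$, and positive weights $y_Z$ with the following property. For each word $Z$ there is one weight for $\bU$ and one for $\bV$, each a constant multiple of $r^{p-6}$ for large $r$. The current
\[
\cJ^v=\sum_{|Z|\le n}y_Zj^v[Z\Psi],\qquad \cJ^r=\sum_{|Z|\le n}y_Zj^r[Z\Psi]-C_0(r_1-r)_+|\Psi|_{n-1}^2
\]
satisfies, for every smooth $\Psi$,
\begin{equation}\label{eq:div}
\pr_v\cJ^v+\pr_r\cJ^r+c\,r^{p-1}|\Psi|_n^2\le2\sum_{|Z|\le n}\Re\langle y_ZZP\Psi,Z\Psi\rangle+C1_I|\Psi|_n^2+C1_{r\le r_1}|P\Psi|_{*,n-1}^2 .
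\end{equation}
\end{proposition}

\begin{proof}
We apply \eqref{eq:id} to each $Z\Psi$. On $I$ any smooth positive weights will do, so only the two ends need attention.

\emph{Large $r$.} For $y=r^{p-6}$, the undifferentiated terms in \eqref{eq:id} equal
\[
r^{p-7}\big(p\|\Psi_-\|^2+(6-p)r^2\|\Psi_+\|^2\big)+O(r^{p-2})|\Psi|_0^2,
\]
apart from the terms containing $\mu_\pm$. These occur only in the equations for $\bU$, and they are $O(r^{p-1})|\bU|_0|\bV|_0$. They are absorbed by giving $\bU$ a small weight relative to $\bV$.

Order the words by length, and those of equal length by decreasing number of factors $\pr_v$. If $Z$ contains $j$ factors $\pr_r$, then
\[
ZP\Psi=PZ\Psi+(0,j\Delta'Z\Psi_+)+R_Z,\qquad |R_Z|_{*,0}\les r^{-1}\sum_{Z'\text{ earlier}}|Z'\Psi|_0+r^{-2}|\Psi|_n .
\]
The middle term has a good sign. Choosing constants in the weights that decrease rapidly along the ordering, and then $r_2$ large, we obtain \eqref{eq:div} for $r\ge r_2$.

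\emph{Near $r_+$.} Let $r_1=r_++\delta$ and $r\le r_1$. Write
\[
S=|\Psi|_n^2,\qquad S^-=\sum_{|Z|\le n}\|Z\Psi_-\|^2,\qquad S^0=\|\pr_r^n\Psi_+\|^2,\qquad S'=|\Psi|_{n-1}^2+|P\Psi|_{*,n-1}^2 .
\]
Let $T$ be the sum of $\|Z\Psi_+\|^2$ over the words $Z\ne\pr_r^n$ of length $n$. The equations express $\cA_0\Psi_+$ through $\pr_r\Psi_-$, and $2\cK\Psi_+$ through $\cA_0\Psi_--\Delta\pr_r\Psi_+$, up to $P\Psi$ and undifferentiated terms. Applying \eqref{eq:ang} to $Z\Psi_+$ with $|Z|=n-1$, we get $T\les S^-+\delta^2S+S'$. For small $\delta$ it follows that
\begin{equation}\label{eq:Sbound}
S\les S^-+S^0+S' .
\end{equation}

Give every word the weight $\varepsilon e^{D(r-r_+)}$, and add $e^{D(r-r_+)}$ to the weight of $\pr_r^n$. Assume that $D\delta$ is small. The first family of weights contributes at least $\varepsilon(DS^--CS)$.

For the additional weight, the top order terms of $[\pr_r^n,P]\Psi$ are $n\Delta'\pr_r^n\Psi_++4nr\pr_v\pr_r^{n-1}\Psi_+$, in the $+$ component. The block of $B$ that maps $\Psi_+$ to the $+$ component is $O(\Delta)$. So the coefficient of $S^0$ is $(2n-3)\Delta'+O(D\delta)$, which is positive. The contribution is at least $cS^0-C(S^-+T+S')$.

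Choose $\varepsilon$ small, then $D$ large, then $\delta$ small. By \eqref{eq:Sbound} the total is at least $cS-CS'$, with $c,C$ independent of $\delta$. The last term of $\cJ^r$ adds at least $C_0|\Psi|_{n-1}^2-CC_0\delta S$. Taking $C_0$ large and then $\delta$ smaller proves \eqref{eq:div}.
\end{proof}

\subsection{Bounded frequencies}

Fix $m$. We identify a function $\psi$ of azimuthal number $m$ with the mode $e^{-i\omega t_*}\psi$, and write $P(\omega)$ for the action of $P$. The densities $|\psi|_n$ and $|f|_{*,n}$ are those of the mode at $t_*=0$. Set
\[
\|\psi\|_{n,p}^2=\int r^{p-1}|\psi|_n^2\,dr,\qquad\|f\|_{*,n,p}^2=\int r^{p+1}|f|_{*,n}^2\,dr .
\]
Let $\Im\omega\ge0$, let $0\le\chi\in C_c^\infty(r_+,\infty)$, and put $f=(P(\omega)+\chi)\psi$. Integrating \eqref{eq:div} over $\{t_*=0\}$ gives
\begin{equation}\label{eq:stat}
\begin{split}
\Im\omega\,\|\psi\|_{n,p+1}^2+\|\psi\|_{n,p}^2+\int_I\chi|\psi|_n^2\le{}&C\int_I|\psi|_n^2+C_\chi\int_{\supp\chi}|\psi|_{n-1}^2\\
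&+C\int r^p|f|_{*,n}|\psi|_n+C\int_{r\le r_1}|f|_{*,n-1}^2 .
\end{split}
\end{equation}
This holds for smooth $\psi$ with $\|\psi\|_{n,p}<\infty$, because the boundary term at infinity then vanishes along a sequence. The constant $C$ does not depend on $\omega,m,\chi$. In particular, taking $\chi=0$,
\begin{equation}\label{eq:stat0}
\|\psi\|_{n,p}^2\les\|P(\omega)\psi\|_{*,n,p}^2+\int_I|\psi|_n^2 .
\end{equation}

For fixed $m$ we may replace $\pr_\varphi$ by $im$ in $\cK$. Then $P(\omega)$ is elliptic in $r>r_+$, with lower order coefficients that are affine in $\omega$. So $\int_I|\psi|_n^2$ is controlled by $P(\omega)\psi$ and by $\|\psi\|_{L^2(I')}$ for a slightly larger interval $I'$, with constants polynomial in $\omega$.

\begin{proposition}\label{prop:bounded}
Fix $m$, $n\ge2$ and $0<p<6$.
\begin{enumerate}
\item[(i)] For $\omega$ in a compact subset of $\{\Im\omega\ge0\}$, every smooth $\psi$ of finite norm satisfies $\|\psi\|_{n,p}\les\|P(\omega)\psi\|_{*,n,p}$.
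\item[(ii)] For smooth, compactly supported $f$ and $\Im\omega\ge0$, there is a unique smooth solution $R(\omega)f$ of $P(\omega)\psi=f$ with all norms $\|\psi\|_{n,p}$ finite. It is holomorphic in $\Im\omega>0$, and continuous up to the real axis with values in $C^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (i) failed, there would be $\omega_j\to\omega$ and $\psi_j$ of norm one with $P(\omega_j)\psi_j\to0$. By \eqref{eq:stat0} and ellipticity, $\|\psi_j\|_{L^2(I')}$ is bounded below. Rellich's theorem gives a non-zero limit, which contradicts Lemma \ref{lem:unique}.

For (ii), let $\cH$ and $\cH_*$ be the completions of the smooth, compactly supported functions in the norms $\|\cdot\|_{n,p+1}$ and $\|\cdot\|_{*,n,p-1}$. As spaces they do not depend on $\omega$. We take the closure of $P(\omega)$ as an operator from $\cH$ to $\cH_*$. Its domain is independent of $\omega$, since $\pr_\omega P(\omega)$ is an isomorphism $\cH\to\cH_*$. Estimate \eqref{eq:stat} extends to this domain.

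For $\Im\omega>0$, use the first term of \eqref{eq:stat} to absorb the source. The argument for (i) then gives $\|\psi\|_\cH\les\|P(\omega)\psi\|_{\cH_*}$, locally uniformly in $\omega$. For large $\Im\omega$ the range is dense, as one sees by taking the Laplace transform of solutions of the Cauchy problem. By the method of continuity, $P(\omega)$ is invertible for all $\Im\omega>0$.

By uniqueness the inverses for different $n$ agree, so $R(\omega)f$ is smooth. By (i), all its norms stay bounded as $\omega$ approaches the real axis, and any two limit points coincide.
\end{proof}

\section{The estimate at real frequencies}\label{sec:real}

\begin{theorem}\label{thm:real}
Let $n\ge2$ and $0<p<6$. For all $\omega\in\mathbb R$, all $m\in\mathbb Z$ and all smooth $\psi$ with $\|\psi\|_{n,p}<\infty$,
\[
\|\psi\|_{n,p}\les\|P(\omega)\psi\|_{*,n+1,p},
\]
with a constant independent of $\omega$ and $m$.
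\end{theorem}

\subsection{Reduction to the radial system}

Expand $Y$ and $G$ in an orthonormal eigenbasis of $\cA(\sigma)$, and transform each term back by Proposition \ref{prop:sep}. This decomposes $\psi$ and $P(\omega)\psi$ into corresponding pieces. For the piece with eigenvalue $\lambda$ put $\varpi=1+|\sigma|+|\lambda|$, and note that $|m|\les\varpi$.

By the elliptic estimate for $\cA(\sigma)$ with parameter $\sigma$, each squared norm of $\psi$ or $P(\omega)\psi$ is comparable to the sum of the squared norms of its pieces. On a piece, the derivatives $\pr_v,\Omega_i$ together count as a factor $\varpi$. It is therefore enough to treat one piece. Define
\[
\mathcal N(Y)^2=\sum_{i\le2}\varpi^{-2i}\int r^{p-1}|\pr_r^iY|_0^2\,dr,\qquad \mathcal N_*(G)^2=\sum_{i\le2}\varpi^{-2i}\int r^{p+1}|\pr_r^iG|_{*,0}^2\,dr .
\]
On compact subsets of $(r_+,\infty)$, system \eqref{eq:rad} expresses $\varpi^{-i}\pr_r^iY$ through $Y$ and derivatives of $G$. Thus the case $n=2$ of \eqref{eq:stat0} reads
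\begin{equation}\label{eq:Nends}
\mathcal N(Y)\les\mathcal N_*(G)+\|Y\|_{L^2(I)} .
\end{equation}
Pieces with bounded $\varpi$ are covered by Proposition \ref{prop:bounded}(i). For the others, Theorem \ref{thm:real} follows from \eqref{eq:stat0} and the next result.

\begin{proposition}\label{prop:ode}
Let $I\subset(r_+,\infty)$ be compact. If $\varpi$ is large, every smooth solution of \eqref{eq:rad} with $\mathcal N(Y)<\infty$ satisfies $\|Y\|_{L^2(I)}\les\varpi^{1/2}\mathcal N_*(G)$.
\end{proposition}

We argue by contradiction. Consider a sequence with $\varpi\to\infty$ and
\begin{equation}\label{eq:contra}
\varpi^{1/2}\mathcal N_*(G)=o(\|Y\|_{L^2(I)}).
\end{equation}
We pass to subsequences freely, and assume that $(\sigma,m,\lambda)/\varpi$ converges. Hats denote the limits of $\sigma,\lambda,K,k,h_1,\mathbb A$ after division by $\varpi$, so that $|\hat\sigma|+|\hat\lambda|=1$. We also put
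\[
\kappa=\frac K{\varpi\sqrt\Delta}\to\hat\kappa,\qquad l=\frac\Lambda{\varpi^2}\to\hat l,\qquad \hat\cV=\hat\kappa^2-\hat l .
\]
We call $\{\hat\cV>0\}$ the \emph{allowed} set and $\{\hat\cV<0\}$ the \emph{forbidden} set. For the rest of this section a prime denotes $\pr_\xi$. Unless an end is mentioned, estimates are meant on compact subsets of $(r_+,\infty)$.

\subsection{The limiting potential}

\begin{lemma}\label{lem:pot}
Every component of the allowed set extends to $r_+$ or to $\infty$. At such an end, $|\hat\kappa|\simeq\Delta^{-1/2}$ or $|\hat\kappa|\simeq r$, respectively. If $\hat\cV$ has a zero, then $\hat l>0$. In that case, either there are at most two zeros and they are simple, or the only zero is a non-degenerate minimum.
\end{lemma}

\begin{proof}
By \eqref{eq:Lambda}, $\hat l\ge0$. Suppose $\hat l=0$. Then $\|(\sD+i\sigma\Gamma)S\|=o(\varpi)$, which forces $\hat\sigma\ne0$. By \eqref{eq:ang}, $|\hat K|\ge r^2|\hat\sigma|$ on $[r_+,\infty)$, and the lemma follows.

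Now let $\hat l>0$. If $\hat\sigma=0$, then $\hat\kappa$ is a constant multiple of $\Delta^{-1/2}$. Otherwise $\hat\kappa=\hat\sigma(r^2+\beta)\Delta^{-1/2}$ for a constant $\beta$, and
\[
\pr_r\frac{r^2+\beta}{\sqrt\Delta}=\frac{r-M}{\Delta^{3/2}}\big(\beta_0(r)-\beta\big),\qquad \beta_0=\frac{2r\Delta}{r-M}-r^2 .
\]
Here $\beta_0(r_+)=-r_+^2$ and $\pr_r\beta_0=2(r-M)+2M(M^2-a^2-Q^2)(r-M)^{-2}>0$. So $\hat\kappa/\hat\sigma$ either has positive derivative everywhere, or is positive with a single critical point, which is a non-degenerate minimum. Finally, $\hat\kappa\to0$ at $r_+$ if $\hat K(r_+)=0$, and $\hat\kappa\to0$ at infinity if $\hat\sigma=0$. Such an end is forbidden.
\end{proof}

\subsection{The almost conserved currents}

On $\{\hat\cV\ge0\}$, \eqref{eq:det} gives $\hat k^2\ge\hat\lambda^2+\hat h_1^2>0$. Fix a component of this closed set, and choose $e=\pm1$ so that $e\hat h_1\hat k\ge0$ on it. We work in a neighbourhood of this component.

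In the variables $\tilde X_1=X_1+eX_2$ and $\tilde X_2=i(X_1-eX_2)$, the matrix $\mathbb A$ is traceless with first row $(e\lambda,b)$, where
\[
b=-(k+eh_1)+i(c_0-eh_0).
\]
Thus $|b|\simeq\varpi$ and $\Im(b'/b)=O(\varpi^{-1})$. Define
\[
U=(\varpi/b)^{1/2}\tilde X_1,\qquad V=(b/\varpi)^{1/2}\tilde X_2+\varpi^{-1}\big(e\lambda-b'/2b\big)U .
\]
Then $|U|+|V|\simeq|X|$. Up to source terms, $U'=\varpi V$ and $\varpi V'=(-\det\mathbb A-e\lambda b'/b+O(1))U$. By \eqref{eq:det},
\begin{equation}\label{eq:UV}
U'=\varpi V+O(|G|),\qquad V'=\big(-\varpi\cV+3i\kappa'+O(\varpi^{-1})\big)U+O(|G|),
\end{equation}
where $\cV$ is real and $\cV=\kappa^2-l+O(\varpi^{-1})$ in $C^2$.

Put
\[
\mathcal E=|V|^2+\cV|U|^2,\qquad\mathcal I=2\Im(\bar UV),\qquad\mathcal R=\Re(\bar UV).
\]
Write $\err$ for any term bounded by $C(\varpi^{-1}|X|^2+|G||X|)$. From \eqref{eq:UV},
\begin{equation}\label{eq:EIR}
\mathcal E'=2\kappa\kappa'|U|^2+3\kappa'\mathcal I+\err,\qquad \mathcal I'=6\kappa'|U|^2+\err,\qquad \mathcal R'=\varpi(|V|^2-\cV|U|^2)+\err .
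\end{equation}
Suppose that two functions $f_1,f_2$ of $\kappa$ satisfy
\begin{equation}\label{eq:f12}
\pr_\kappa f_1=-3f_2,\qquad 3f_1+\kappa f_2+(\kappa^2-l)\pr_\kappa f_2=0 .
\end{equation}
Then \eqref{eq:EIR} gives $(f_1\mathcal I+f_2\mathcal E)'=\kappa'\pr_\kappa f_2\,(|V|^2-\cV|U|^2)+\err$, and hence
\begin{equation}\label{eq:cons}
\big(f_1\mathcal I+f_2\mathcal E-\varpi^{-1}\kappa'\,\pr_\kappa f_2\,\mathcal R\big)'=\err .
\end{equation}

In the allowed set, let $\eta$ be the square root of $\kappa^2-l$ that has the sign of $\kappa$. Since $\pr_\kappa(\kappa+\eta)=(\kappa+\eta)/\eta$, the equations \eqref{eq:f12} hold for the two currents
\[
\mathcal Q_{\rm out}=(\kappa+\eta)^3(\mathcal E/\eta-\mathcal I),\qquad \mathcal Q_{\rm in}=(\kappa+\eta)^{-3}(\mathcal E/\eta+\mathcal I).
\]
Up to $O(\varpi^{-1})|X|^2$, these equal $|\kappa+\eta|^{\pm3}\,|V\mp i\eta U|^2/|\eta|$. In particular their sum is comparable to $|X|^2$. The combination
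\begin{equation}\label{eq:Q}
\mathcal Q=l^3\mathcal Q_{\rm in}-\mathcal Q_{\rm out}=2\kappa(4\kappa^2-3l)\,\mathcal I-2(4\kappa^2-l)\,\mathcal E
\end{equation}
has polynomial coefficients. So \eqref{eq:cons} holds for $\mathcal Q$ across the zeros of $\hat\cV$ as well.

\subsection{The turning points and the trapped set}

\begin{lemma}\label{lem:turn}
Let $\xi_1<\xi_2$ lie on opposite sides of a zero of $\hat\cV$, close to it but at a distance bounded below. Then
\[
\int_{\xi_1}^{\xi_2}|X|^2\les\varpi^{1/2}\Big(|X(\xi_1)|^2+|X(\xi_2)|^2+\int_{\xi_1}^{\xi_2}|G|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\delta=1/\varpi$, and let $\mathcal D$ be the quantity in parentheses. By Lemma \ref{lem:pot}, on $[\xi_1,\xi_2]$ we have $|\cV'|\ge c$ or $\cV''\ge c$. So $\{|\cV|\le t\}$ has measure $O(t^{1/2})$. Since $\hat\kappa\ne0$, we also have $|\kappa'|\les|\cV'|+\delta$.

The set $\{\cV\ge-\delta\}$ is a union of at most two intervals, each starting at some $\xi_i$, along which $\cV$ decreases. On these intervals put $\tilde{\mathcal E}=|V|^2+\max(\cV,\delta)|U|^2$. By \eqref{eq:UV}, its derivative in the direction away from $\xi_i$ is at most $C\vartheta\tilde{\mathcal E}+C|G|\tilde{\mathcal E}^{1/2}$, where
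\[
\vartheta=(|\cV'|+\delta)\cV^{-1/2}\ \text{ on }\{\cV>\delta\},\qquad \vartheta=\delta^{-1/2}\ \text{ on }\{|\cV|\le\delta\}.
\]
Here we have dropped the term $\cV'|U|^2$, which has a good sign. Since $\int\vartheta\les1$, Gr\"onwall's inequality gives $\tilde{\mathcal E}\les\mathcal D$. The contribution of this set to the integral is at most $C\mathcal D\int\max(\cV,\delta)^{-1}\les\delta^{-1/2}\mathcal D$.

The remaining set $\{\cV<-\delta\}$ is an interval, and $|\mathcal R|\les\delta^{-1/2}\mathcal D$ at its endpoints. On it, \eqref{eq:EIR} gives $\mathcal R'\ge c|X|^2-C|G|^2$. Integrating proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ode}}

Let $I_1$ be a union of small intervals centred at the zeros of $\hat\cV$, and let $I_0$ be the union of the concentric intervals of half the length. Enlarge $I$ so that it contains $I_1$ and the interval in \eqref{eq:Nends}. Choosing $\xi_1,\xi_2\in I_1\setminus I_0$ by averaging, we get from Lemma \ref{lem:turn}
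\[
\|Y\|_{L^2(I)}\les\varpi^{1/4}\big(\|Y\|_{L^2(I\setminus I_0)}+\mathcal N_*(G)\big).
\]
By \eqref{eq:contra} we may therefore normalize so that
\begin{equation}\label{eq:norm}
\|Y\|_{L^2(I\setminus I_0)}=1,\qquad \mathcal N_*(G)=o(\varpi^{-1/4}).
\end{equation}
Let $\chi_0$ be a smooth function that vanishes on $I_0$ and equals $1$ outside $I_1$. Applying \eqref{eq:Nends} to $\chi_0Y$ gives
\begin{equation}\label{eq:Nbd}
\mathcal N(\chi_0Y)\les1 .
\end{equation}
Consequently $\|X\|_{L^2}\les\varpi^{1/4}$ and $\int|\err|\to0$ on every compact set. We now show that $X\to0$ in $L^2$ on compact sets away from the zeros of $\hat\cV$. This contradicts \eqref{eq:norm}.

\medskip\noindent\emph{Step 1: the forbidden set.} There $\hat{\mathbb A}$ has the real eigenvalues $\pm(-\hat\cV)^{1/2}$. Let $X_\pm$ be the components of $X$ in a smooth eigenbasis. Then $(|X_+|^2-|X_-|^2)'\ge c\varpi|X|^2-C|G||X|$. Multiplying by a cutoff and integrating shows that $X\to0$ locally in $L^2$.

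\medskip\noindent\emph{Step 2: the allowed set.} Fix a component. By \eqref{eq:Nbd}, $X$ is bounded at some points of a fixed compact subset of it. By \eqref{eq:cons}, $X$ is then locally uniformly bounded. Moreover $\mathcal Q_{\rm in}$ and $\mathcal Q_{\rm out}$ converge locally uniformly to constants $q_{\rm in},q_{\rm out}\ge0$. It remains to show that both constants vanish.

\medskip\noindent\emph{Step 3: the ends.} Near an allowed end, the limits of $|b|/\varpi$, $|\eta|$ and $|\kappa|$ are comparable to each other and large. By the definition of $U$ and $V$, the limiting linear forms therefore satisfy $|V\pm i\eta U|^2/|\eta|\les|X|^2$, uniformly up to the end.

Suppose the component extends to infinity. There $|X|^2\simeq r^3|Y|_0^2$ and $|\hat\kappa+\hat\eta|\simeq r$. Hence $q_{\rm in}\les|Y|_0^2+o(1)$. By \eqref{eq:Nbd}, $q_{\rm in}\int^\infty r^{p-1}dr<\infty$, so $q_{\rm in}=0$.

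Suppose the component extends to $r_+$. In the limit, $V-i\eta U$ is a left eigenvector of $\hat{\mathbb A}$ with eigenvalue $-i\hat\eta$. Apply this linear form to
\[
\varpi^{-2}\Theta\,(\Theta^{-1}X)''=(\hat{\mathbb A}-i\hat\kappa)^2X+o(1),
\]
where $o(1)$ is meant locally in $L^2$. Since $\Theta^{-1}X=(\Delta^{-1/4}Y_+,\Delta^{-3/4}Y_-)$, we obtain
\[
|\hat\kappa+\hat\eta|\,q_{\rm out}\les\Delta^{1/2}\varpi^{-4}|\pr_r^2Y|^2+o(1)
\]
locally in $L^1$, with a constant that is uniform up to $r_+$. As $|\hat\kappa+\hat\eta|\simeq\Delta^{-1/2}$, \eqref{eq:Nbd} gives $q_{\rm out}\int_{r_+}\Delta^{-1}dr<\infty$. So $q_{\rm out}=0$.

\medskip\noindent\emph{Step 4: conclusion.} By Lemma \ref{lem:pot} there are three cases.

If the component is all of $(r_+,\infty)$, both constants vanish by Step 3.

Suppose the component ends at a simple zero. By Step 1 we can choose points just beyond that zero at which $X\to0$. Then \eqref{eq:cons} and \eqref{eq:Q} give $\hat l^3q_{\rm in}=q_{\rm out}$, with $\hat l>0$. One of the two constants vanishes by Step 3, so both do. This case includes all superradiant frequencies, because the two sides of the barrier are treated separately.

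Suppose finally that $\hat\cV$ has a double zero. By Step 3, $\mathcal Q\to\hat l^3q_{\rm in}\ge0$ on its left and $\mathcal Q\to-q_{\rm out}\le0$ on its right. These limits are equal by \eqref{eq:cons}, so both are zero.

This proves Proposition \ref{prop:ode}, and with it Theorem \ref{thm:real}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The inhomogeneous estimate}

\begin{proposition}\label{prop:forward}
Let $n\ge2$ and $0<p<6$. Let $F$ be smooth and compactly supported, and let $\Psi$ be the solution of $P\Psi=F$ that vanishes for very negative $t_*$. Then
\[
\iint r^{p-1}|\Psi|_n^2\,dr\,dv\les\iint r^{p+1}|F|_{*,n+1}^2\,dr\,dv .
\]
\end{proposition}

\begin{proof}
Different azimuthal numbers are orthogonal for these norms. So we may fix $m$, provided the final constant does not depend on it. Let $\hat F(\omega)=\int e^{i\omega t_*}F\,dt_*$ and $\Phi(\omega)=R(\omega)\hat F(\omega)$. We regard $\Phi$ as taking values in $L^2(\{r\le r_3\})$, for an arbitrary $r_3$. For large $y_1$, the energy estimate gives
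\begin{equation}\label{eq:inv}
\Psi=\frac1{2\pi}\int_{\Im\omega=y_1}e^{-i\omega t_*}\Phi(\omega)\,d\omega,
\end{equation}
and $\Phi$ decays rapidly on this line. By Theorem \ref{thm:real} it also decays rapidly on the real axis. We claim that
\begin{equation}\label{eq:order}
\log\|\Phi(\omega)\|\le C(1+|\omega|)^C\qquad\text{for }0\le\Im\omega\le y_1,
\end{equation}
where $C$ may depend on $m$ and $F$.

Granting this, the Phragm\'en--Lindel\"of principle shows that $\Phi$ decays rapidly throughout the strip. We may then move the contour in \eqref{eq:inv} to the real axis. Plancherel's theorem and Theorem \ref{thm:real} give the proposition, with a constant independent of $m$. We prove \eqref{eq:order} in two steps.

\medskip\noindent\emph{Step 1: a determinant.} Use \eqref{eq:stat} with $n=2$, and take $\chi$ equal to a large constant on $I$. Since $|\psi|_1\le|\omega|^{-1}|\psi|_2$, the first two terms on the right are absorbed when $|\omega|>\omega_0$. As in Proposition \ref{prop:bounded}, $P(\omega)+\chi$ then has a holomorphic inverse $R_\chi(\omega)$ on
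\[
\mathbb H=\{\Im\omega>0,\ |\omega|>\omega_0\}.
\]
On sources with a fixed compact support, $R_\chi$ is bounded polynomially in $\omega$, uniformly as $\Im\omega\to0$.

Let $T(\omega)=\chi R_\chi(\omega)$, acting on $H^2$ functions of azimuthal number $m$ supported in $\supp\chi$. By ellipticity it maps into $H^3$, with a polynomial bound. Hence its Schatten norm satisfies $\|T\|_4\le C|\omega|^C$. If $Tf=f$, then $P(\omega)R_\chi f=0$, so $f=0$. Thus $1-T$ is invertible on $\mathbb H$, and
\[
R(\omega)f=R_\chi\big(f+(1-T)^{-1}\chi R_\chi f\big).
\]

The regularized determinant $d(\omega)=\det_4(1-T(\omega))$ is holomorphic and has no zeros in $\mathbb H$. The standard bounds \cite[\S XI.9]{DS} are
\[
|d|+\|d\,(1-T)^{-1}\|\le C\exp(C\|T\|_4^4).
\]
They give $\log|d|\le C|\omega|^C$ and $\log\|\Phi\|\le C|\omega|^C-\log|d|$ in $\mathbb H\cap\{\Im\omega\le2y_1\}$. By the first term of \eqref{eq:stat}, for large $y_1$ the spectral radius of $T$ is at most $1/2$ on $\Im\omega=y_1$. On that line, therefore, $|\log|d||\le C\|T\|_4^4\le C|\omega|^C$.

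\medskip\noindent\emph{Step 2: harmonic majorants.} Let $x_0$ be real with $|x_0|$ large. The function $C|x_0|^C-\log|d|$ is positive and harmonic in $\{|\Re\omega-x_0|<2y_1,\ 0<\Im\omega<2y_1\}$. Apply Harnack's inequality in discs of radius $y_1$ centred on the line $\Im\omega=y_1$. This gives
\[
\log\|\Phi(\omega)\|\le\frac{M_0}{\Im\omega}\qquad\text{for }|\Re\omega-x_0|\le y_1,\quad0<\Im\omega\le y_1,
\]
with $M_0\le C|x_0|^C$.

Consider the triangle with vertices $x_0\pm y_1$ and $x_0+iy_1$. The harmonic function
\[
2M_0\Re\Big(\frac1{\omega-x_0+y_1}+\frac1{x_0+y_1-\omega}\Big)
\]
is positive inside it, and is at least $M_0/\Im\omega$ on the two slanted sides. The function $\Phi$ is continuous on the closed triangle, and bounded on the base independently of $x_0$. Since $\log\|\Phi\|$ is subharmonic, the maximum principle gives $\log\|\Phi(x_0+iy)\|\le C+4M_0/y_1$ for $0\le y\le y_1$. For bounded $x_0$ we use continuity. This proves \eqref{eq:order}.
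\end{proof}

\subsection{Boundedness and integrated decay}

Let $P\Psi=0$. Integrate \eqref{eq:div} over $\{\tau_1\le\tau\le\tau_2,\ t_*\le t_1\}$ and let $t_1\to\infty$. The fluxes through the horizon and through $\{t_*=t_1\}$ have a good sign. So, for $0<p<6$,
\begin{equation}\label{eq:cond}
E^n_p(\tau_2)+\int_{\tau_1}^{\tau_2}B^n_p\,d\tau\les E^n_p(\tau_1)+\int_{\tau_1}^{\tau_2}\!\!\int_I|\Psi|_n^2\,dr\,d\tau .
\end{equation}
By Gr\"onwall's inequality, $E^{n+1}_p(\tau)\les E^{n+1}_p(\tau_1)$ for $\tau_1\le\tau\le\tau_1+1$.

Now let $p>1$. Let $\chi_1(\tau)$ be a smooth function that vanishes near $\tau\le\tau_1$ and equals $1$ for $\tau\ge\tau_1+1$. Then
\[
F=P(\chi_1\Psi)=\chi_1'\big(\zeta'\Psi_-+\Gamma\Psi_+,\ (2(r^2+a^2)-\zeta'\Delta)\Psi_+-\Gamma\Psi_-\big).
\]
The coefficients here are bounded, with all their derivatives. Hence $\iint r^p|F|_{*,n+1}^2\les E^{n+1}_p(\tau_1)$.

Cutting $F$ off smoothly at large $t_*$ makes it compactly supported, and does not change the solution at earlier times. Proposition \ref{prop:forward}, with $p-1$ in place of $p$, therefore bounds $\iint_I|\chi_1\Psi|_n^2$ by $E^{n+1}_p(\tau_1)$. Inserting this in \eqref{eq:cond} proves \eqref{eq:main}.

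\subsection{Polynomial decay}

We use the pigeonhole argument of \cite{DR2}. Let $0<\vartheta\le1$, $1<p-\vartheta<p<6$ and $\tau\ge1$. By \eqref{eq:main} and the bound $E_{p-1}\les B_p$, there is $\tau'\in[\tau/2,\tau]$ such that
\[
E^{n+1}_{p-1}(\tau')\les\tau^{-1}E_p^{n+2}(\tau/2),\qquad E^{n+1}_p(\tau')\les E^{n+2}_p(\tau/2).
\]
H\"older's inequality, followed by \eqref{eq:main} from $\tau'$ onwards, gives
\[
E^n_{p-\vartheta}(\tau)+\int_\tau^\infty B^n_{p-\vartheta}\les E^{n+1}_{p-\vartheta}(\tau')\les\tau^{-\vartheta}E^{n+2}_p(\tau/2).
\]
At most five such steps lead from $p'$ to $p$. Together with \eqref{eq:main}, this proves \eqref{eq:decay}.

Finally, apply the Sobolev inequality on unit boxes in $(\tau,r)$ times $\mathbb S^2$. With \eqref{eq:decay}, it bounds the square of the left-hand side of \eqref{eq:point} by $Cr^{1-p}(1+\tau)^{p-p'}E^{|Z|+13}_{p'}(0)$. Take $p'=6-\delta$, with $p=1+\delta$ when $\tau\ge r$ and $p=p'$ otherwise. This gives \eqref{eq:point}. \qed

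\appendix
\section{Explicit computations}\label{app}

We write $L=\bar\eth-\alpha\pr_v$ and $L'=\eth+\alpha\pr_v$. Note that $\pr_\theta\qb=-\pr_\theta q=\alpha$.

\subsection{Derivation of the system \eqref{eq:P}}\label{app:system}

In the notation of \cite{G1}, with all derivatives conformal, the relations of \cite[Proposition 5.7]{G1} are
\begin{align*}
P_F\big(\nabla_3A+\tfrac12\operatorname{tr}\underline X\,A\big)&=\tfrac12\mathcal D\hot\Bfr+3H\hot\Bfr-(3\bar P_W+2|P_F|^2)\Ffr,\\
\nabla_4\Ffr+\big(\tfrac32\overline{\operatorname{tr}X}+\tfrac12\operatorname{tr}X\big)\Ffr&=-\tfrac12\mathcal D\hot\Xfr-\tfrac12(3H+\Hb)\hot\Xfr-P_FA,\\
\nabla_4\Bfr+3\overline{\operatorname{tr}X}\,\Bfr&=P_F(\overline{\mathcal D}\cdot A+\overline{\Hb}\cdot A)-(3\bar P_W-2|P_F|^2)\Xfr,\\
\nabla_3\Xfr+\tfrac12\overline{\operatorname{tr}\underline X}\,\Xfr&=-\overline{\mathcal D}\cdot\Ffr-\overline H\cdot\Ffr-2\Bfr .
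\end{align*}
Here $P_F$ and $P_W$ are the middle Maxwell and Weyl components. The background values are
\[
P_F=\frac Q{\qb^2},\qquad 3\bar P_W\pm2|P_F|^2=-\frac{2\mu_\mp}{\qb^3},\qquad \operatorname{tr}X=\frac2q,\qquad \operatorname{tr}\underline X=-\frac{2\Delta}{q\qb^2}.
\]
For a tensor $f$ of rank $s$ and conformal type $c$, let $[f]=(\qb/q)^{s/2}f_{1\cdots1}$ be its component in the Kinnersley tetrad. The pairs $(s,c)$ for $A,\Ffr,\Bfr,\Xfr$ are $(2,2),(2,1),(1,1),(1,2)$. The spin coefficients of that tetrad give
\[
[\nabla_4f]=\Big(\pr_r+\frac{2\cK}\Delta\Big)[f],\qquad[\nabla_3f]=-\frac\Delta{|q|^2}\Big(\pr_r+\frac{c\Delta'}\Delta-\frac{c+s}{\qb}-\frac{c-s}q\Big)[f].
\]
For $s=1$,
\[
[\mathcal D\hot f]=\frac1q\Big(L'+\frac{(c-1)\alpha}q\Big)[f],\qquad[H\hot f]=\frac\alpha{|q|^2}[f],\qquad[\Hb\hot f]=-\frac\alpha{q^2}[f].
\]
For $s=2$,
\[
[\overline{\mathcal D}\cdot f]=\frac2{\qb}\Big(L-\frac{(c+2)\alpha}{\qb}\Big)[f],\qquad[\overline H\cdot f]=-\frac{2\alpha}{|q|^2}[f],\qquad[\overline\Hb\cdot f]=\frac{2\alpha}{\qb^2}[f].
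\]
Substitute $\mathfrak a=\Delta^2[A]$, $\mathfrak x=\Delta^2[\Xfr]/2Q$, $\mathfrak f=-\Delta q[\Ffr]/Q$ and $\mathfrak b=-\Delta\qb^3[\Bfr]/2Q$. The four relations become, in order,
\begin{align*}
(\pr_r-3/\qb)\mathfrak a&=(L'+3\alpha/\qb)\mathfrak b+2\mu_-\mathfrak f,&(\fD+3\Delta/\qb)\mathfrak f&=(L'+3\alpha/\qb)\mathfrak x+q\qb^{-2}\mathfrak a,\\
(\fD+3\Delta/\qb)\mathfrak b&=-(L-3\alpha/\qb)\mathfrak a-2\mu_+\mathfrak x,&(\pr_r-3/\qb)\mathfrak x&=-(L-3\alpha/\qb)\mathfrak f-2q\qb^{-2}\mathfrak b .
\end{align*}
These are the components of $P\Psi=0$.

\subsection{Proof of Proposition \ref{prop:sep}}\label{app:sep}

Let $\cP=\left(\begin{smallmatrix}-L&-\fD\\\pr_r&-L'\end{smallmatrix}\right)$ and $\cP'=\left(\begin{smallmatrix}-L'&\fD\\-\pr_r&-L\end{smallmatrix}\right)$. Up to order and sign, the components of $P\Psi$ are those of
\[
F_1=\cP\bU-\frac3{\qb}N\bU-2\Big(3\mu+\frac{Q^2\qb}{q^2}J\Big)\bV,\qquad F_2=\cP'\bV+\frac3{\qb}N\bV-\frac q{2\qb^2}(3-J)\bU .
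\]
We have
\begin{equation}\label{eq:etha}
\bar\eth\alpha-\alpha\eth=2a\pr_\varphi+4ia\cos\theta,\qquad\alpha\bar\eth-\eth\alpha=2a\pr_\varphi+2ia\cos\theta .
\end{equation}
Matrix multiplication then gives $N^2=|q|^2-M(q+\qb)+Q^2$ and
\begin{gather*}
[\cP,\qb]=NJ,\qquad[\cP,q]=-JN,\qquad[\cP',\qb]=JN,\qquad[\cP',q]=-NJ,\\
\cP N-N\cP'=-2|q|^2\pr_v+3(q-M)-(\qb-M)J,\qquad\cP'N-N\cP=2|q|^2\pr_v-(q-M)(3-J).
\end{gather*}
Since $|\mu|^2-Q^2N^2/|q|^2=M^2-Q^2$, the inverse of \eqref{eq:T} is
\begin{equation}\label{eq:Tinv}
(M^2-Q^2)\bU=2\mu\tilde\bU-\frac{2Q}qN\tilde\bV,\qquad(M^2-Q^2)\bV=\frac{\bar\mu}Q\tilde\bV-\frac1{\qb}N\tilde\bU .
\end{equation}
The matrix $N/r$ and its derivatives are bounded when the two components of a column carry the weights $1$ and $r$. This proves $|Y|_n\simeq|\Psi|_n$.

Apply $\cP$ to $\tilde\bU$, and eliminate $\cP\bU$ and $\cP'\bV$ in favour of $F_1,F_2$. The terms in $\bU$ add up to $3MN\bU/2\qb$. The coefficient of $J\bV$ is $Q^2q^{-2}(M\qb-Q^2+N^2-q(\qb-M))=0$. The remaining undifferentiated terms add up to $3M\mu\bV$.

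Similarly, apply $\cP'$ to $\tilde\bV$. The terms in $\bV$ cancel. The coefficient of $(3-J)\bU$ is a multiple of $N^2-(q-M)\qb+Mq-Q^2=0$. We obtain
\[
\cP\tilde\bU=2h_0\tilde\bV-2Q^2\qb\,\pr_v\bV+\tilde F_1,\qquad\cP'\tilde\bV=Qq\,\pr_v\bU+\tilde F_2,
\]
where $(\tilde F_1,\tilde F_2)$ is the image of $(F_1,F_2)$ under the map \eqref{eq:T}. This defines $G$ and proves the equivalence of the source norms. Inserting \eqref{eq:Tinv} gives
\[
(\cP-\gamma N\pr_v)\tilde\bU=(g+h)\tilde\bV+\tilde F_1,\qquad(\cP'+\gamma N\pr_v)\tilde\bV=(g-h)\tilde\bU+\tilde F_2,
\]
with $g=h_0+i\nu a\cos\theta\,\pr_v$. Written in components, this is \eqref{eq:sep}. \qed

\subsection{Proof of \eqref{eq:det} and \eqref{eq:Lambda}}\label{app:det}

From $Q^2\Delta-(Mr-Q^2)^2=Q^2a^2-(M^2-Q^2)r^2$ we get
\[
k^2-h_1^2=K^2/\Delta+2\gamma\sigma K+\gamma^2\sigma^2a^2-2\gamma\sigma^2r^2,
\]
which is the first identity in \eqref{eq:det}. The second follows from $-\det\mathbb A=\lambda^2-h^2+(ik+c_0)^2$ and
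\[
kc_0+h_0h_1=3\sigma r-\frac{3\Delta'K}{4\Delta}=\frac32\,\pr_\xi\Big(\frac K{\sqrt\Delta}\Big).
\]

For \eqref{eq:Lambda}, write $\cA=\cA_0+i\gamma\sigma\Gamma+gJ$. By \eqref{eq:etha}, $\sD\Gamma+\Gamma\sD=-2iam+O(1)$. Also $\Gamma^2=-a^2\sin^2\theta$, and $J$ anticommutes with $\sD$ and $\Gamma$. Hence
\[
\cA^2=\cA_0^2+2\gamma am\sigma+\gamma(\gamma+2)a^2\sigma^2\sin^2\theta+\nu^2a^2\sigma^2\cos^2\theta+O(1+|\sigma|).
\]
Use $\nu^2=\gamma(\gamma+2)$ and pair with $S$.

\subsection{Derivation of \eqref{eq:S}}\label{app:whiting}

Under the substitution $i\sigma r=-\pr_z$ we have $h=h_0+\nu(\pr_z+i\sigma r_0)$ and
\[
\sigma^2\Delta=-\pr_z^2-2iM\sigma\pr_z+\sigma^2(a^2+Q^2),\quad \sigma K=-\pr_z^2+a^2\sigma^2+am\sigma,\quad -i\sigma\Delta'=2\pr_z+2iM\sigma .
\]
We also use $2h_0\nu=3(\gamma+2)$, $(\gamma+2)r_0=\gamma M$ and $\nu r_0=\gamma Q$. Expanding \eqref{eq:O} gives
\begin{align*}
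(z+\gamma)\mathcal O={}&-z(z-2)\pr_z^2+\Big(2z-\gamma-6+\frac{\gamma(\gamma+2)}{z+\gamma}\Big)\pr_z-iM\sigma\Big(2z^2\pr_z-\frac{z(2z+\gamma)}{z+\gamma}\Big)\\
&+(\lambda-h_0)\Big(\lambda+h_0-\frac\nu{z+\gamma}\Big)-2am(z+\gamma)\sigma+\sigma^2\Big(\frac{M^2z^3}{z-2}-\mathcal W\Big).
\end{align*}
The first line on the right equals
\[
-\varrho^{-1}\pr_z\,z(z-2)\varrho\,\pr_z-iM\sigma\varrho^{-1}(z^2\varrho\,\pr_z+\pr_z\,z^2\varrho)=-\varrho^{-1}\Xi^{-1}\pr_z\,z(z-2)\varrho\,\pr_z\,\Xi-\frac{M^2\sigma^2z^3}{z-2},
\]
because $\pr_z\Xi/\Xi=iM\sigma z/(z-2)$. This proves $\mathcal O=z^3\Xi^{-1}\mathcal S\,\Xi$.

\begin{thebibliography}{99}\small
\bibitem{Ch} S. Chandrasekhar, \emph{The Mathematical Theory of Black Holes}, Oxford University Press, 1983.
\bibitem{CL} E. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.
\bibitem{DR1} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, arXiv:0811.0354.
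\bibitem{DR2} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, arXiv:0910.4957.
\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
\bibitem{DGS} \'O. Dias, M. Godazgar and J. Santos, \emph{Linear mode stability of the Kerr--Newman black hole and its quasinormal modes}, Phys. Rev. Lett. 114 (2015).
\bibitem{DS} N. Dunford and J. Schwartz, \emph{Linear Operators, Part II}, Interscience, 1963.
\bibitem{G0} E. Giorgi, \emph{The linear stability of Reissner--Nordstr\"om spacetime: the full subextremal range $|Q|<M$}, Comm. Math. Phys. 380 (2020).
\bibitem{G1} E. Giorgi, \emph{Electromagnetic-gravitational perturbations of Kerr--Newman spacetime: the Teukolsky and Regge--Wheeler equations}, arXiv:2002.07228.
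\bibitem{G2} E. Giorgi, \emph{Boundedness and decay for the Teukolsky system in Kerr--Newman spacetime I: the case $|a|,|Q|\ll M$}, arXiv:2311.07408.
\bibitem{GW} E. Giorgi and J. Wan, \emph{Boundedness and decay for the Teukolsky system in Kerr--Newman spacetime II: the case $|a|\ll M$, $|Q|<M$ in axial symmetry}, arXiv:2407.10750.
\bibitem{GK} I. Gohberg and M. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, AMS, 1969.
\bibitem{He} L. He, \emph{The linear stability of weakly charged and slowly rotating Kerr--Newman black holes}, arXiv:2301.08557.
\bibitem{Hi} P. Hintz, \emph{Perturbations of Kerr--Newman black holes: separation and mode stability}, arXiv:2609.33661.
\bibitem{Mi} P. Millet, \emph{Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$}, arXiv:2302.06946.
\bibitem{MG} V. Moncrief and N. Gudapati, \emph{A positive-definite energy functional for the axisymmetric perturbations of Kerr--Newman black holes}, preprint, 2021.
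\bibitem{PV} O. Petersen and A. Vasy, \emph{Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited}, preprint.
\bibitem{SR} Y. Shlapentokh-Rothman, \emph{Quantitative mode stability for the wave equation on the Kerr spacetime}, Ann. Henri Poincar\'e 16 (2015).
\bibitem{SRT} Y. Shlapentokh-Rothman and R. Teixeira da Costa, \emph{Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range $|a|<M$}, arXiv:2007.07211 and arXiv:2302.08916.
\bibitem{TZ} S.-H. Tang and M. Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998).
\bibitem{Wh} B. Whiting, \emph{Mode stability of the Kerr black hole}, J. Math. Phys. 30 (1989).
\end{thebibliography}

\end{document}
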